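\documentclass[11pt]{amsart}

\usepackage{amsmath,amsfonts,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\nC}{\mathbb C}
\newcommand{\nR}{\mathbb R}
\newcommand{\cP}{{\mathcal P}}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Operators preserving roots in sectors]{Linear Operators Preserving Roots \\ in Sectors, Half-Lines and Intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We characterize the linear operators on complex polynomials, of bounded or unbounded degree, which preserve the property of having all roots in a closed sector, double sector, half-line or interval. These cases of the P\'olya--Schur problem were left open by Borcea and Br\"and\'en. For a half-line, and for real operators on a convex sector, we show that it is enough to examine the images of the polynomials $z^a(1+wz)^b$. The proof rests on an extension of Grace's theorem to convex sectors. The method also solves the problem for convex polygons.
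\end{abstract}

\maketitle

\section{Introduction}

Write $\cP$ for the space of complex polynomials in one variable and $\cP_n$ for the subspace of those of degree at most $n$. Given a closed set $\Omega\subset\nC$, let $\pi(\Omega)$ consist of the nonzero polynomials whose roots all lie in $\Omega$, and put $\pi_n(\Omega)=\pi(\Omega)\cap\cP_n$. The P\'olya--Schur problem asks: Which linear operators $T:\cP_n\to\cP$ map $\pi_n(\Omega)$ into $\pi(\Omega)\cup\{0\}$, and which operators on $\cP$ do so for every $n$?

P\'olya and Schur \cite{PS} treated diagonal operators and real roots. Borcea and Br\"and\'en \cite{BB} solved the problem for closed circular domains and their boundaries. They ended their article with five open cases: open circular domains, sectors and double sectors, strips, half-lines, and intervals. Here we solve the problem for sectors, double sectors, half-lines and intervals.

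We take our lead from \'Curgus and Mascioni \cite{CM}, who proved that an operator on $\cP_n$ moves roots by a bounded amount exactly when it is an invertible linear combination of derivatives. Their idea is to let polynomials with a single root speak for all polynomials. The form of the operator is extracted from its action on $(z-w)^k$, and Grace's theorem then shows that the worst displacement occurs at $z^n$. The same reduction underlies \cite{BB}. For a sector it fails, and our task is to repair it.

For $0\le\alpha<\pi$ set
\[
S_\alpha=\{y\neq0:|\arg y|\le\alpha\},\qquad \Omega_\alpha=\{0\}\cup(-S_\alpha).
\]
Thus $\Omega_0=(-\infty,0]$. Let $S_\alpha^\circ$ be the interior of $S_\alpha$ if $\alpha>0$, and let $S_0^\circ=(0,\infty)$. To see the failure, define $T$ on $\cP_2$ by
\[
T1=Tz^2=2z,\qquad Tz=1+z^2 .
\]
Then $T(1+wz)^2=2(z+w)(1+wz)$, which belongs to $\pi(\Omega_\alpha)$ for every $w\in S_\alpha$. Nevertheless $Tz$ has the roots $\pm i$, which lie outside $\Omega_\alpha$ when $\alpha<\pi/2$.

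The offending polynomial $z$ has one root at the vertex $0$ of the sector and has lost the other to the vertex $\infty$. This suggests keeping one movable multiple root and allowing the remaining roots to sit at the two vertices. Accordingly we define the \emph{symbols} of $T$ by
\begin{equation}\label{eqG}
G_{a,b}(\zeta,w)=\bigl(T[z^a(1+wz)^b]\bigr)(\zeta),\qquad a,b\ge0,\quad a+b\le n .
\end{equation}
The central part of our result, Theorem~\ref{tmain}, can be put as follows.

Let $0\le\alpha<\pi/2$ and let $T$ have rank at least two. If $\alpha>0$, assume that $T$ is real, that is, it maps real polynomials to real polynomials. Then these two statements are equivalent.
\begin{enumerate}[{\rm (i)}]
\item $T$ maps $\pi_n(\Omega_\alpha)$ into $\pi(\Omega_\alpha)\cup\{0\}$.
\item Each symbol $G_{a,b}$ either vanishes identically or has no zeros in $(\nC\setminus\Omega_\alpha)\times S_\alpha^\circ$.
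\end{enumerate}
For a non-real operator on a sector one more condition is needed, at a single point $\zeta$; see Theorem~\ref{tsec} and Example~\ref{exii}. Intervals, non-convex sectors, double sectors and convex polygons have criteria of the same kind.

Of the five cases listed in \cite{BB}, open circular domains were settled by Melamud \cite{M} and strips by Br\"and\'en and Chasse \cite{BC}. The work closest to ours is that of Leake \cite{L}, who extended Grace's theorem to intervals and rays and characterized a subclass of the corresponding preservers. We know of no earlier description of all preservers of a half-line, an interval or a sector. For the limiting behavior of roots under the classical preservers see \cite{CJ}.

Our method also has predecessors. Hoeffding \cite{H} reduced real extremal problems for symmetric multi-affine functions on a cube to points whose coordinates take only one value besides $0$ and $1$. Related reductions are the half-degree principle \cite{R} and the extensions of the Grace--Walsh--Szeg\H{o} theorem in \cite{DRS}. Following a zero along a connected family until it first appears on an edge is the idea behind the edge theorem of robust control \cite{BHH}.

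Two things are not done here. For operators on $\cP$ our criterion is a countable family of polynomial conditions; we do not obtain a single entire symbol as in \cite{BB}. Also, for sectors the inputs are always complex polynomials; the variant in which only real polynomials are admitted is not treated.

The article has ten short sections. Section~\ref{sG} recalls Grace's theorem and passes from operators to functionals. Sections~\ref{stwo} and \ref{sesc} contain the two main lemmas, which are combined in Section~\ref{sGS} into a version of Grace's theorem for sectors. The preservers are described in Sections~\ref{ssec}--\ref{swide}, operators of unbounded degree are covered in Section~\ref{smain}, and Section~\ref{sex} gives examples.

We fix some notation. For $y\in\nC^b$ put
\[
f_y(z)=\prod_{i=1}^b(1+y_iz)=\sum_{j=0}^b e_j(y)z^j .
\]
The elements of $\pi_n(\Omega_\alpha)$ are the polynomials $cz^af_y$ with $c\ne0$, $y\in S_\alpha^b$ and $a+b\le n$. Each of them is a limit of constant multiples of polynomials $f_y$ with $y\in(S_\alpha^\circ)^n$.

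Throughout, $W$ is a nonempty connected open subset of $\nC$. A polynomial is \emph{admissible} if it is $0$ or has no roots in $W$. Every point counts as a root of the polynomial $0$. By Hurwitz's theorem, a limit of admissible polynomials of bounded degree is admissible. We call $T:\cP_n\to\cP$ an \emph{$(\Omega,W)$-preserver} if $Tf$ is admissible for all $f\in\pi_n(\Omega)$. The P\'olya--Schur problem is the case in which $W$ runs through the components of $\nC\setminus\Omega$. An affine change of variable brings any closed sector or half-line to the form $\Omega_\alpha$. Classical facts about polynomials can be found in \cite{RS}.

\section{Grace's theorem and linear functionals}\label{sG}

We use Grace's theorem in the following form; see \cite[Section~3.4]{RS}.

\begin{theorem}[Grace--Walsh--Szeg\H{o}]\label{tGWS}
Let $\Phi$ be a symmetric polynomial in $b$ variables which is affine in each of them, and let $H$ be an open half-plane. For each $y\in H^b$ there is $w\in H$ such that $\Phi(y)=\Phi(w,\dots,w)$.
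\end{theorem}

\begin{definition}
Let $L$ be a linear functional on $\cP_n$ and put $\ell_k=L(z^k)$. The \emph{support} of $L$ is $\{k:\ell_k\ne0\}$. The \emph{forms} of $L$ are the polynomials
\[
L_{a,b}(y)=L(z^af_y)=\sum_{j=0}^b\ell_{a+j}\,e_j(y),\qquad y\in\nC^b,\quad a+b\le n .
\]
We say that $L$ is \emph{$\alpha$-stable} if no nonzero form $L_{a,b}$ vanishes at a point of $S_\alpha^b$. We say that $L$ \emph{passes the $\alpha$-test} if no nonzero form vanishes at a point $(w,\dots,w)$ with $w\in S_\alpha$.
\end{definition}

The form $L_{a,b}$ is nonzero exactly when the support meets $[a,a+b]$. If $k<k'$ are consecutive elements of the support, then
\begin{equation}\label{eqbin}
L_{k,k'-k}(w,\dots,w)=\ell_k+\ell_{k'}w^{k'-k}.
\end{equation}

An operator $T$ gives the functionals $L^\zeta(f)=(Tf)(\zeta)$, and
\[
L^\zeta_{a,b}(w,\dots,w)=G_{a,b}(\zeta,w).
\]

\begin{remark}\label{rsupp}
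Suppose that every $Tz^k$ is admissible. Then all the functionals $L^\zeta$, $\zeta\in W$, have the same support $\{k:Tz^k\neq0\}$. Hence $L^\zeta_{a,b}$ is nonzero if and only if $G_{a,b}$ is nonzero. If $G_{a,b}=0$, then $T(z^af_y)=0$ for all $y\in\nC^b$.
\end{remark}

Operators of rank at most one need no theory. For infinite $\Omega$ the polynomials of degree $n$ in $\pi(\Omega)$ span $\cP_n$. So such an operator is a preserver exactly when its range consists of admissible polynomials. For larger rank we use the following argument from \cite{BB}.

\begin{lemma}\label{lint}
Let $T:\cP_n\to\cP$ have rank at least two, and let $Tg$ be admissible for each $g\in\pi(\Omega)$ of degree $n$. If $f$ has degree $n$ and all its roots are interior to $\Omega$, then $Tf$ has no roots in $W$.
\end{lemma}
\begin{proof}
Otherwise $Tf=0$. For any $g\in\cP_n$ and small $\varepsilon\ne0$, the polynomial $f+\varepsilon g$ has degree $n$ and lies in $\pi(\Omega)$. Hence $Tg=\varepsilon^{-1}T(f+\varepsilon g)$ is admissible. But a space of dimension at least two contains a nonzero polynomial vanishing at any given point of $W$.
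\end{proof}

\begin{lemma}\label{lface}
Let $U\subset\nC$ be open and contain $(0,\infty)$. If $L_{0,n}$ has no zeros in $U^n$, then no nonzero form $L_{a,b}$ has a zero in $U^b$.
\end{lemma}
\begin{proof}
Locally uniformly in $y$,
\[
L_{a,b}(y)=\lim_{M\to+\infty}M^{-a}L_{0,n}(M,\dots,M,\,y,\,M^{-1},\dots,M^{-1}),
\]
where $M$ appears $a$ times and $M^{-1}$ appears $n-a-b$ times. Apply Hurwitz's theorem on each component of $U^b$.
\end{proof}

\section{Forms in two variables}\label{stwo}

By a \emph{polygon} we mean a set with nonempty interior which is either the convex hull of finitely many points or a sector $S_\alpha\cup\{0\}$ with $0<\alpha<\pi/2$. The next lemma says that a zero with two different coordinates survives small perturbations, unless it can be pushed into a vertex.

\begin{lemma}\label{ltwo}
Let $E$ be either $(0,\infty)$ or a polygon with its vertices removed. Let
\[
\psi(x,y)=A+B(x+y)+Cxy .
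\]
Assume that $Z=\{(x,y)\in E^2:\psi(x,y)=0\}$ is compact and contains a point $(x_0,y_0)$ with $x_0\ne y_0$. Let $\psi_m$ be polynomials of the same shape with $\psi_m\to\psi$.
\begin{enumerate}[{\rm (a)}]
\item If $E=(0,\infty)$, then for large $m$ the $\psi_m$ have zeros in $E^2$ which tend to $(x_0,y_0)$.
\item In the other case there is a compact subset $Q$ of the interior of $E$ such that $\psi_m$ has a zero in $Q^2$ for all large $m$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $B^2=AC$, then $\psi$ is constant or equals $C(x-p)(y-p)$. Being nonempty, $Z$ then contains a set $\{p\}\times E$ with $p\in E$, and so it is not compact. Thus $B^2\ne AC$, and $\psi(x,y)=0$ means that $y=\sigma(x)$, where
\[
\sigma(x)=-\frac{A+Bx}{B+Cx}
\]
is a M\"obius involution. It interchanges $x_0$ and $y_0$. The functions $\sigma_m$ defined in the same way by $\psi_m$ converge to $\sigma$ uniformly near each finite point that is not a pole of $\sigma$.

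Call $E$ itself an edge in case (a), and call the open sides of the polygon edges in case (b). Suppose that $x_0$ and $y_0$ lie on edges $E_1$ and $E_2$, possibly equal. Let $\Gamma_1$ and $\Gamma_2$ be the lines containing them, with $\infty$ added. We claim that
\begin{equation}\label{eqGam}
\sigma(\Gamma_1)\ne\Gamma_2 .
\end{equation}
Otherwise the nonempty set $\{x\in E_1:\sigma(x)\in E_2\}$ is relatively open in $E_1$. It is also compact, being the projection of $Z\cap(E_1\times E_2)$. This is impossible, because $E_1$ is connected and not compact.

(a) By \eqref{eqGam} the extended real line and its image under $\sigma$ are different circles. Both pass through $x_0$ and $y_0$, so they cross transversally. Hence $\im\sigma(x)$ changes sign as the real variable $x$ passes through $x_0$. By the intermediate value theorem there are real $x_m\to x_0$ such that $\sigma_m(x_m)$ is real, and then $\sigma_m(x_m)\to y_0$.

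(b) Let $E^\circ$ be the interior of $E$. It suffices to find $x_1\in E^\circ$ with $\sigma(x_1)\in E^\circ$, for then $Q$ can be the union of $\{x_1\}$ and a small closed disk about $\sigma(x_1)$. Assume that there is no such point. The open set $\sigma(E^\circ)$ then misses $E^\circ$, and hence misses $E$. Consequently $x_0$ and $y_0$ lie on edges.

Let $H_i$ be the closed half-plane that is bounded by $\Gamma_i$ and contains $E$. Near $y_0$ the set $E$ coincides with $H_2$, and $\sigma(E)$ coincides with $\sigma(H_1)$. So the circular domains $H_2$ and $\sigma(H_1)$ have $y_0$ on their boundaries and have no common interior points near $y_0$. Send $y_0$ to $\infty$ by a M\"obius map. The two domains become closed half-planes whose interiors have bounded, and therefore empty, intersection.

On the other hand, $x_0\in H_2$ and $x_0=\sigma(y_0)\in\sigma(H_1)$. Since $x_0\ne y_0$, the two half-planes share a finite point. They must therefore have the same boundary, which contradicts \eqref{eqGam}.
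\end{proof}

\section{Zeros that escape to a vertex}\label{sesc}

To apply Lemma~\ref{ltwo} we need compactness. Some care is required, because the support of a functional may have gaps. In this section we consider sequences $y^m\in S_\alpha^b$ for which there are $0\le p\le q\le b$ with
\begin{equation}\label{eqsplit}
y^m_i\to\infty\ \ (i\le p),\qquad y_i^m\to\eta_i\ne0\ \ (p<i\le q),\qquad y_i^m\to0\ \ (i>q).
\end{equation}
With $\eta=(\eta_{p+1},\dots,\eta_q)$ we then have
\begin{equation}\label{eqlim}
g_m:=\frac{f_{y^m}}{y_1^m\cdots y_p^m}\longrightarrow z^pf_\eta .
\end{equation}

\begin{lemma}\label{lrho}
Let $0\le\alpha<\pi/2$. For $y\in S_\alpha^b$ the numbers $e_0(y),\dots,e_b(y)$ are nonzero, and $\rho_j(y):=e_j(y)/e_{j-1}(y)\in S_\alpha$ for $1\le j\le b$. Under \eqref{eqsplit}, $\rho_j(y^m)\to\infty$ for $j\le p$ and $\rho_j(y^m)\to0$ for $j>q$.
\end{lemma}
\begin{proof}
The set $-S_\alpha$ is convex and omits $0$. By the Gauss--Lucas theorem it contains all the roots of $f_y,f_y',\dots,f_y^{(b)}$. Hence the $e_j(y)$ are nonzero, and
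\[
j\rho_j(y)=\frac{f_y^{(j)}(0)}{f_y^{(j-1)}(0)}=\sum_{\xi}\Bigl(-\frac1\xi\Bigr),
\]
where $\xi$ runs over the roots of $f_y^{(j-1)}$. All the terms lie in $S_\alpha$. So the sum lies in $S_\alpha$, and its modulus is at least $\cos\alpha\cdot\max|\xi|^{-1}$.

If $j\le p$, then by \eqref{eqlim} the polynomials $g_m^{(j-1)}$ converge to a nonzero polynomial vanishing at $0$. One of their roots therefore tends to $0$, and $\rho_j(y^m)\to\infty$. The last claim follows from this one and the identity $\rho_j(y)=1/\rho_{b-j+1}(y_1^{-1},\dots,y_b^{-1})$.
\end{proof}

\begin{lemma}\label{lesc}
Let $L^m\to L$ be functionals on $\cP_n$, all with the same support as $L$, and let $\alpha_m\to\alpha$ in $[0,\pi/2)$. Assume that $L$ passes the $\alpha$-test and that $L_{a,b}$ is nonzero. Let $y^m\in S_{\alpha_m}^b$ satisfy $L^m_{a,b}(y^m)=0$. If no subsequence of $(y^m)$ converges in $(\nC\setminus\{0\})^b$, then some nonzero form $L_{a',b'}$ with $b'<b$ has a zero in $S_\alpha^{b'}$.
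\end{lemma}
\begin{proof}
Replacing each functional by its composition with multiplication by $z^a$ on $\cP_b$, we may assume that $a=0$ and $b=n$. Pass to a subsequence and permute the coordinates so that \eqref{eqsplit} holds. Then $\eta_i\in S_\alpha$ and $q-p<b$. By \eqref{eqlim}, $L_{p,q-p}(\eta)=0$. If the support meets $[p,q]$, this proves the lemma.

Suppose that it does not. Let $k$ be the largest element of the support below $p$, and let $k'$ be the smallest one above $q$. At least one of them exists. By Lemma~\ref{lrho}, $e_j(y^m)/e_k(y^m)\to0$ for $j<k$, and $e_j(y^m)/e_{k'}(y^m)\to0$ for $j>k'$. So the equation $L^m_{0,b}(y^m)=0$ reads
\[
e_k(y^m)\bigl(\ell_k+o(1)\bigr)+e_{k'}(y^m)\bigl(\ell_{k'}+o(1)\bigr)=0,
\]
where a term is omitted if its index does not exist. A single term cannot vanish for large $m$. Hence both indices exist, and
\[
\rho_{k+1}(y^m)\cdots\rho_{k'}(y^m)\to-\ell_k/\ell_{k'}\ne0 .
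\]
Every factor lies in $S_{\alpha_m}$, so the product equals $w_m^{k'-k}$ for some $w_m\in S_{\alpha_m}$. A limit point $w$ of $(w_m)$ lies in $S_\alpha$ and satisfies $\ell_k+\ell_{k'}w^{k'-k}=0$. By \eqref{eqbin}, $L$ fails the $\alpha$-test, a contradiction.
\end{proof}

Applying the lemma with $L^m=L$ and $\alpha_m=\alpha$ gives the following.

\begin{corollary}\label{ccomp}
Let $0\le\alpha<\pi/2$, and let $L$ pass the $\alpha$-test without being $\alpha$-stable. Choose a nonzero form $L_{a,b}$ which has a zero in $S_\alpha^b$, with $b$ as small as possible. Then the set of its zeros in $S_\alpha^b$ is compact, and each of them has two different coordinates.
\end{corollary}

\section{Grace's theorem for sectors}\label{sGS}

The main tool of the article is that stability cannot be lost along a family of functionals which pass the test.

\begin{theorem}\label{tcont}
Let $\Lambda$ be a connected metric space. Let the functionals $L^\lambda$ on $\cP_n$ and the angles $\alpha_\lambda\in[0,\pi/2)$ depend continuously on $\lambda\in\Lambda$. Assume that all $L^\lambda$ have the same support and that each $L^\lambda$ passes the $\alpha_\lambda$-test. If $L^\lambda$ is $\alpha_\lambda$-stable for one $\lambda$, then it is so for all $\lambda$.
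\end{theorem}
\begin{proof}
We show that the set $I$ of those $\lambda$ for which $L^\lambda$ is $\alpha_\lambda$-stable is open and closed. Let $\lambda_m\to\lambda$, and write $L^m,\alpha_m$ and $L,\alpha$ for the corresponding functionals and angles.

Suppose first that no $\lambda_m$ lies in $I$. Along a subsequence there is a fixed pair $(a,b)$ such that $L^m_{a,b}$ is nonzero and vanishes at some $y^m\in S_{\alpha_m}^b$. If a subsequence of $(y^m)$ converges in $(\nC\setminus\{0\})^b$, its limit is a zero of $L_{a,b}$ in $S_\alpha^b$. Otherwise Lemma~\ref{lesc} supplies a zero of another nonzero form. In both cases $\lambda\notin I$. Thus $I$ is open.

Suppose next that all $\lambda_m$ lie in $I$, while $\lambda\notin I$. Take the form $L_{a,b}$ of Corollary~\ref{ccomp} and one of its zeros $y\in S_\alpha^b$. By symmetry we may assume that $y_1\ne y_2$. For $i\geq3$ choose $y_i^m\in S_{\alpha_m}$ with $y_i^m\to y_i$, and put
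\[
\psi=L_{a,b}(\cdot,\cdot,y_3,\dots,y_b),\qquad \psi_m=L^m_{a,b}(\cdot,\cdot,y^m_3,\dots,y^m_b).
\]
The zero set of $\psi$ in $S_\alpha^2$ is compact, so Lemma~\ref{ltwo} applies with $E=S_\alpha$. For large $m$ it gives a zero of $\psi_m$ in $(0,\infty)^2$ if $\alpha=0$, and in $Q^2$ if $\alpha>0$. Both sets lie in $S_{\alpha_m}^2$ for large $m$. Since $L^m_{a,b}$ is a nonzero form, this contradicts $\lambda_m\in I$. Thus $I$ is closed.
\end{proof}

\begin{theorem}\label{tGS}
Let $0\le\alpha<\pi/2$ and let $L$ pass the $\alpha$-test. Each of the following conditions implies that $L$ is $\alpha$-stable.
\begin{enumerate}[{\rm (a)}]
\item The numbers $\ell_0,\dots,\ell_n$ are real.
\item No nonzero form of $L$ vanishes at a point whose coordinates are positive and take at most two values.
\end{enumerate}
\end{theorem}
\begin{proof}
The functional $L$ passes the $\beta$-test for every $\beta\in[0,\alpha]$. By Theorem~\ref{tcont} it is therefore enough to prove that $L$ is $0$-stable.

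Under (a), formula \eqref{eqbin} shows that all the nonzero $\ell_k$ have the same sign. Then $0$-stability is clear.

Assume (b), and suppose that $L$ is not $0$-stable. Take the form $L_{a,b}$ of Corollary~\ref{ccomp} for the angle $0$. Among its zeros in $(0,\infty)^b$ choose one, $y$, whose largest coordinate $M$ is as small as possible. By (b) the coordinates of $y$ take at least three values, so we may assume that $y_1<y_2<M$. Multiply $y_3,\dots,y_b$ by $1-1/m$. For large $m$, Lemma~\ref{ltwo}(a) lets us restore the equation $L_{a,b}=0$ by a small real change of $y_1$ and $y_2$. All coordinates of the new zero are smaller than $M$, a contradiction.
\end{proof}

\section{Convex sectors}\label{ssec}

\begin{theorem}\label{tsec}
Let $0<\alpha<\pi/2$, let $T:\cP_n\to\cP$ have rank at least two, and fix $\zeta_0\in W$. Then $T$ is an $(\Omega_\alpha,W)$-preserver if and only if every nonzero symbol $G_{a,b}$ satisfies the following two conditions.
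\begin{enumerate}[{\rm (a)}]
\item $G_{a,b}$ has no zeros in $W\times S_\alpha^\circ$.
\item $\bigl(T[z^a(1+uz)^c(1+vz)^{b-c}]\bigr)(\zeta_0)\ne0$ for all $u,v>0$ and $0\le c\le b$.
\end{enumerate}
If $T$ is real and $W$ meets $\nR$, then condition {\rm (b)} can be omitted.
\end{theorem}
\begin{proof}
Let $T$ be a preserver. The monomials belong to $\pi_n(\Omega_\alpha)$, so Remark~\ref{rsupp} applies. By Lemma~\ref{lint}, for $\zeta\in W$ the form $L^\zeta_{0,n}$ has no zeros in $(S_\alpha^\circ)^n$. By Lemma~\ref{lface}, no nonzero form $L^\zeta_{a,b}$ has a zero in $(S_\alpha^\circ)^b$. This gives (a) and (b).

Conversely, assume (a) and (b). The case $b=0$ of (a) says that every $Tz^k$ is admissible, so Remark~\ref{rsupp} applies again. Fix $\beta\in[0,\alpha)$. By (a), each $L^\zeta$ with $\zeta\in W$ passes the $\beta$-test. By (b) and Theorem~\ref{tGS}(b), $L^{\zeta_0}$ is $\beta$-stable. If $T$ is real and $W$ meets $\nR$, we instead take a real point of $W$ and use Theorem~\ref{tGS}(a). Theorem~\ref{tcont} with $\Lambda=W$ now shows that every $L^\zeta$ is $\beta$-stable.

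Since $\beta<\alpha$ was arbitrary, $Tf_y$ has no roots in $W$ for any $y\in(S_\alpha^\circ)^n$. Passing to limits, $Tf$ is admissible for all $f\in\pi_n(\Omega_\alpha)$.
\end{proof}

\section{Half-lines and intervals}\label{shalf}

In this section $W=\nC\setminus J$, where $J\subset\nR$ is a closed bounded interval or a closed half-line. An admissible polynomial is then a complex multiple of a real one. This forces the operator itself to be essentially real.

\begin{lemma}\label{lreal}
Let $T:\cP_n\to\cP$ have rank at least two. Assume that $Tz^k$ and $T(1+wz)^k$ are admissible for all $k\le n$ and $w>0$. Then a nonzero constant multiple of $T$ is real.
\end{lemma}
\begin{proof}
We begin with an observation. Let $R$ and $Q$ be linearly independent real polynomials, and let $R+\lambda Q=\mu V$ with $V$ real. Then $\lambda$ is real. Indeed $\mu\neq0$ and $\im(1/\mu)R+\im(\lambda/\mu)Q=0$, so both $1/\mu$ and $\lambda/\mu$ are real.

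Put $P_k=Tz^k$, and let $m$ be the least index such that $P_0,\dots,P_m$ span a space of dimension two. Scale $T$ so that $P_m$ is real. For $j<m$ we have $P_j=c_jP$, where $P$ is real and independent of $P_m$. Applying the observation to
\[
T(1+wz)^m=w^mP_m+\Bigl(\sum_{j<m}\binom mj c_jw^j\Bigr)P
\]
shows that the sum in parentheses is real for all $w>0$. So all the $c_j$ are real.

Now let $k>m$, and assume that $P_0,\dots,P_{k-1}$ are real and $P_k\ne0$. The real polynomials $R_w=\sum_{j<k}\binom kj w^jP_j$, $w>0$, span a space of dimension at least two. Hence one of them is independent of $P_k$. The observation, applied to $T(1+wz)^k=R_w+w^kP_k$, shows that $P_k$ is real.
\end{proof}

\begin{theorem}\label{thalf}
An operator $T:\cP_n\to\cP$ of rank at least two is an $(\Omega_0,W)$-preserver if and only if no nonzero symbol $G_{a,b}$ has a zero in $W\times(0,\infty)$.
\end{theorem}
\begin{proof}
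Either statement implies the hypothesis of Lemma~\ref{lreal}. So we may assume that $T$ is real, and Remark~\ref{rsupp} applies. Fix $\zeta_0\in\nR\setminus J$.

Assume the condition on the symbols. Then each $L^\zeta$, $\zeta\in W$, passes the $0$-test, and $L^{\zeta_0}$ is $0$-stable by Theorem~\ref{tGS}(a). By Theorem~\ref{tcont} every $L^\zeta$ is $0$-stable. Hence, for $y\in(0,\infty)^b$, the polynomial $T(z^af_y)$ is $0$ if $G_{a,b}=0$ and has no roots in $W$ otherwise.

Conversely, let $T$ be a preserver. We claim that the nonzero numbers among $(Tz^k)(\zeta_0)$ have the same sign. Each $z^k$ is a limit of positive multiples of polynomials $f_y$ with $y$ in the convex set $\{y_1>\dots>y_n>0\}$. If the claim fails, then $L^{\zeta_0}_{0,n}$ takes both signs on this set, and so it vanishes at some point $y$ of the set. As $Tf_y$ is admissible, $Tf_y=0$.

The polynomial $f_y$ has $n$ simple negative roots. So $f_y+\varepsilon g\in\pi_n(\Omega_0)$ for every real $g\in\cP_n$ and all small real $\varepsilon$. Therefore $Tg$ is admissible for every real $g$. Since the rank is at least two, some real $g$ has $Tg\ne0$ and $(Tg)(\zeta_0)=0$. This contradiction proves the claim.

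It follows that a nonzero symbol satisfies $G_{a,b}(\zeta_0,w)\ne0$ for all $w>0$. Thus the admissible polynomial $G_{a,b}(\cdot,w)$ is not $0$, and it has no roots in $W$.
\end{proof}

\begin{corollary}\label{cint}
Let $p<q$. An operator $T:\cP_n\to\cP$ is a $([p,q],W)$-preserver if and only if, for each $m\le n$, one of the following holds.
\begin{enumerate}[{\rm (a)}]
\item $T\cP_m$ is spanned by one admissible polynomial.
\item $\dim T\cP_m\ge2$ and, whenever $a+b+c=m$, the polynomial
\[
(\zeta,x)\mapsto\bigl(T[(z-q)^a(z-x)^b(z-p)^c]\bigr)(\zeta)
\]
vanishes identically or has no zeros in $W\times(p,q)$.
\end{enumerate}
\end{corollary}
\begin{proof}
Define an automorphism of $\cP_m$ by $(U_mf)(z)=(z-p)^mf\bigl(\frac{z-q}{z-p}\bigr)$. It maps $\pi_m(\Omega_0)$ onto the set of polynomials of degree $m$ in $\pi([p,q])$. With $x=(p+wq)/(1+w)$,
\[
U_m[z^a(1+wz)^b]=(1+w)^b(z-q)^a(z-x)^b(z-p)^{m-a-b}.
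\]
Apply Theorem~\ref{thalf} to $TU_m$, or the remark preceding Lemma~\ref{lint} if $TU_m$ has rank at most one.
\end{proof}

\section{Wide sectors, double sectors and polygons}\label{swide}

We return to a general $W$. Throughout this section $T:\cP_n\to\cP$ has rank at least two.

\begin{definition}
For $U\subset\nC$, we say that $T$ \emph{passes the two-root test on $U$} if $T[(1+uz)^c(1+vz)^{n-c}]$ has no roots in $W$ for all $u,v\in U$ and $0\le c\le n$.
\end{definition}

Let $U$ be the union of two open half-planes. We can apply Theorem~\ref{tGWS} to the coordinates that lie in the first half-plane, and then to the remaining ones. This shows that
\begin{equation}\label{eqtwo}
\text{$T$ passes the two-root test on $U$}\iff L^\zeta_{0,n}\ne0\text{ on $U^n$ for all $\zeta\in W$}.
\end{equation}
For $\pi/2\le\alpha<\pi$ the set $S_\alpha^\circ$ is such a union. So \eqref{eqtwo}, Lemma~\ref{lint} and a passage to the limit give at once:

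\begin{theorem}\label{twide}
Let $\pi/2\le\alpha<\pi$. Then $T$ is an $(\Omega_\alpha,W)$-preserver if and only if it passes the two-root test on $S_\alpha^\circ$.
\end{theorem}

Now let $0<\alpha<\pi/2$ and consider the double sector $\Delta_\alpha=\Omega_\alpha\cup(-\Omega_\alpha)$. Put
\[
U=S_\alpha^\circ\cup(-S_\alpha^\circ),\qquad U_\pm=U\cup\{y:\pm\im y>0\}.
\]
Each of $U_+$ and $U_-$ is the union of two open half-planes.

\begin{theorem}\label{tdouble}
$T$ is a $(\Delta_\alpha,W)$-preserver if and only if one of the following holds.
\begin{enumerate}[{\rm (a)}]
\item $T$ passes the two-root test on $U_+$ or on $U_-$.
\item $Tz^k=0$ for $0<k<n$, and neither of the polynomials $T1\pm w^n\,Tz^n$ has a root in $W$ for any $w\in S_\alpha^\circ$.
\end{enumerate}
\end{theorem}
\begin{proof}
By Lemma~\ref{lint} and a passage to the limit, $T$ is a preserver exactly when $L^\zeta_{0,n}$ has no zeros in $U^n$ for every $\zeta\in W$. This follows from (a) by \eqref{eqtwo}. If $Tz^k=0$ for $0<k<n$, it is equivalent to (b), because the products $y_1\cdots y_n$ with $y\in U^n$ are the numbers $\pm w^n$ with $w\in S_\alpha^\circ$.

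It remains to derive (a) for a preserver such that $Tz^k\ne0$ for some $0<k<n$. Let $L=L^\zeta$ with $\zeta\in W$. By Remark~\ref{rsupp}, $\ell_k\ne0$. So by Lemma~\ref{lface} the form
\[
L_{k-1,2}(x,y)=\ell_{k-1}+\ell_k(x+y)+\ell_{k+1}xy
\]
has no zeros in $U^2$. Every complex number can be written as $x+y$, and also as $1/x+1/y$, with $x,y\in U$. Hence $\ell_{k+1}\ne0$ and $\ell_{k-1}\ne0$. Repeating the argument shows that the support is $\{0,\dots,n\}$, so all the forms of $L$ are nonzero.

Let $\hat U=U\cup\{0,\infty\}$, a connected subset of the Riemann sphere. By Lemma~\ref{lface}, the expression $L\bigl(\prod_{i=1}^n(s_i+t_iz)\bigr)$ is nonzero whenever all the ratios $y_i=t_i/s_i$ lie in $\hat U$. The complement of $\hat U$ has two components, $C_+$ above the real axis and $C_-$ below it. The zero $-\ell_0/\ell_1$ of $L_{0,1}$ lies in one of them. Since $W$ is connected, it is the same one for all $\zeta$; say it is $C_-$.

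Put $\hat U_+=\hat U\cup C_+$. We show by induction on $j$ that the expression has no zeros in $\hat U_+^{\,j}\times\hat U^{n-j}$. Assume this for some $j<n$, and let all the ratios except $y_{j+1}$ range over the connected set $\hat U_+^{\,j}\times\hat U^{n-j-1}$. As a function of $y_{j+1}$ the expression has exactly one zero on the sphere. This zero varies continuously and avoids $\hat U$. When the other ratios are $0$, it equals $-\ell_0/\ell_1$. So it always lies in $C_-$, which completes the induction. The case $j=n$ shows that $T$ passes the two-root test on $U_+$.
\end{proof}

Finally let $K$ be a bounded polygon with vertices $v_1,\dots,v_r$, translated so that $0$ is an interior point. The following theorem, applied in each degree $m\le n$, describes the $(K,W)$-preservers.

\begin{theorem}\label{tpoly}
$Tf$ is admissible for every $f\in\pi(K)$ of degree $n$ if and only if $Tf$ has no roots in $W$ for every $f$ of degree $n$ of the form
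\[
(z-w)^b\prod_{j=1}^r(z-tv_j)^{a_j},\qquad 0\le t<1,\quad w\in tK .
\]
\end{theorem}
\begin{proof}
Necessity follows from Lemma~\ref{lint}. For sufficiency, fix $\zeta\in W$ and put $\Phi(x)=L^\zeta\bigl(\prod_{i=1}^n(z-x_i)\bigr)$. It is enough to show that $\Phi$ has no zeros in $(tK)^n$ for any $t<1$.

Otherwise let $t$ be the least value for which there is a zero. By hypothesis $t>0$. Choose a zero $x\in(tK)^n$ with as many coordinates at vertices of $tK$ as possible. By hypothesis two of its other coordinates differ, say $x_1\ne x_2$. By the choice of $x$, no zero of $\Phi(\cdot,\cdot,x_3,\dots,x_n)$ in $(tK)^2$ has a vertex as a coordinate. So Lemma~\ref{ltwo}(b) applies, with $E$ equal to $tK$ minus its vertices. Multiply $x_3,\dots,x_n$ by $s/t$, where $s<t$ is so close to $t$ that the lemma yields a zero and $Q\subset sK$. We obtain a zero of $\Phi$ in $(sK)^n$, a contradiction.
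\end{proof}

\section{The main theorem in all degrees}\label{smain}

An operator on $\cP_\infty:=\cP$ is a preserver exactly when its restriction to $\cP_n$ is a preserver for all large $n$. If its rank is at least two, the same is true of these restrictions. So the results of Sections~\ref{ssec}--\ref{swide} also solve the problem in unbounded degree, for each of the sets considered there. We record the two basic cases.

\begin{theorem}\label{tmain}
Let $1\le n\le\infty$ and $0\le\alpha<\pi/2$, and let $T:\cP_n\to\cP$ have rank at least two. If $\alpha>0$, assume that $T$ is real. The following statements are equivalent.
\begin{enumerate}[{\rm (a)}]
\item $T$ maps $\pi(\Omega_\alpha)\cap\cP_n$ into $\pi(\Omega_\alpha)\cup\{0\}$.
\item Each symbol $G_{a,b}$, $a+b\le n$, vanishes identically or has no zeros in $(\nC\setminus\Omega_\alpha)\times S_\alpha^\circ$.
\end{enumerate}
For $\alpha=0$ they are also equivalent to:
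\begin{enumerate}[{\rm (a)}]
\setcounter{enumi}{2}
\item After $T$ is multiplied by a suitable nonzero constant, every $Tz^k$ has nonnegative coefficients, and $T[z^a(1+wz)^b]$ is $0$ or has only real roots for all $w>0$ and $a+b\le n$.
\end{enumerate}
\end{theorem}
\begin{proof}
The equivalence of (a) and (b) follows from Theorems~\ref{tsec} and \ref{thalf} with $W=\nC\setminus\Omega_\alpha$.

Let $\alpha=0$. Under (c), a nonzero symbol gives for each $w>0$ a nonzero polynomial with nonnegative coefficients and real roots. Its roots lie in $\Omega_0$, so (b) holds. Under (a), Lemma~\ref{lreal} and the proof of Theorem~\ref{thalf} let us scale $T$ so that it is real and all the numbers $(Tz^k)(1)$ are nonnegative. A real polynomial in $\pi(\Omega_0)$ which is positive at $1$ has nonnegative coefficients. Hence (c) holds.
\end{proof}

\section{Examples}\label{sex}

\begin{example}
For a diagonal operator $Tz^k=\gamma_kz^k$ we have
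\[
G_{a,b}(\zeta,w)=\zeta^a\sum_{j=0}^b\binom bj\gamma_{a+j}(w\zeta)^j .
\]
So for $\alpha=0$ and $n=\infty$, Theorem~\ref{tmain} reduces to the criterion of P\'olya and Schur in terms of Jensen polynomials.
\end{example}

\begin{example}
For $r\ge2$ let $V_r\bigl(\sum c_kz^k\bigr)=\sum c_{rk}z^k$. The operator $V_2$ does not preserve real-rootedness, since it sends $(z^2+z-1)(z^2+2z-1)$ to $z^2+1$. The symbols of $V_r$ are
\[
G_{a,b}(\zeta,w)=w^{-a}Q_{a,b}(w^r\zeta),\qquad Q_{a,b}=V_r[z^a(1+z)^b].
\]
By \cite{AESW}, a polynomial with nonnegative coefficients has only real roots exactly when the Toeplitz matrix of its coefficients is totally nonnegative. This property passes to submatrices, so $Q_{a,b}\in\pi(\Omega_0)\cup\{0\}$.

Let $0<r\alpha<\pi$. Theorem~\ref{tsec} with $W=\nC\setminus\Omega_{r\alpha}$ shows that $V_r$ maps $\pi(\Omega_\alpha)$ into $\pi(\Omega_{r\alpha})\cup\{0\}$. The angle is best possible, because $V_r(1+e^{i\alpha}z)^r=1+e^{ir\alpha}z$. The supports here have gaps, which is the situation handled by Lemma~\ref{lesc}.
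\end{example}

\begin{example}\label{exii}
Condition (b) of Theorem~\ref{tsec} cannot be omitted for non-real operators. Let $n=2$, $\alpha=\pi/18$ and $W=\nC\setminus\Omega_\alpha$. Define $L$ by $\ell_0=-1-4i$, $\ell_1=i$ and $\ell_2=1$. The roots of $L_{0,1}(w)$, $L_{1,1}(w)$ and $L_{0,2}(w,w)$ are
\[
4-i,\qquad -i,\qquad -i\pm\sqrt2\,(1+i).
\]
None of them lies in $S_\alpha\cup\{0\}$. So all the polynomials $L_{a,b}(w,\dots,w)$ are bounded away from $0$ on $S_\alpha$. Put
\[
Tf=L(f)\,(z+1)+\varepsilon f(0)\,(z-1).
\]
Since $(\zeta-1)/(\zeta+1)$ is bounded on $W$, every symbol of $T$ satisfies condition (a) of Theorem~\ref{tsec} when $\varepsilon>0$ is small. However, $1+4z+z^2$ has negative roots, and its image is $\varepsilon(z-1)$.
\end{example}

\end{document}
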